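\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{defi}[prop]{Definition}
\newtheorem{exam}[prop]{Example}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\fm}{\mathfrak m}
\newcommand{\DT}{\mathrm{DT}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\wt}{\mathrm{wt}}

\begin{document}

\title[Initial data for GW and FJRW invariants]{The initial data for the GW and FJRW invariants of the quintic threefold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive wall-crossing relations among the curve counts of the quintic threefold and solve them exactly. As a result, the recursions for its Gromov-Witten and Fan-Jarvis-Ruan-Witten invariants need initial data only in the window $5d/2\le g-1\le\fm(d)$, where $\fm(d)<\sqrt{10d^3/27}$ is explicit. The relations used leave every entry of this window free. No initial data are needed in genus $g\le 60$.
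\end{abstract}

\maketitle

\section{Introduction}

Let $X\subset\mathbb P^4$ be a smooth quintic threefold, with GW invariants $N_{g,d}$. Write $\Theta_{g,k}$ for the genus $g$ FJRW invariant of $([\mathbb C^5/\ZZ_5],x_1^5+\cdots+x_5^5)$ with $k$ markings of monodromy $\zeta_5^2$. It vanishes unless $k\equiv 2g-2 \pmod 5$.

Using Mixed-Spin-P fields, Chang, Li, Li and Liu \cite[Theorems 1.1, 1.2]{CLLL} found recursions that evaluate $N_{g,d}$ for $d\ge g$, and $\Theta_{g,k}$ for $k\ge 7g-2$. The invariants outside these ranges are the initial data. This paper is about making the set of initial data smaller.

We use the Gopakumar-Vafa invariants $n_{g,d}$, defined by the triangular change of variables
\begin{equation}\label{GV}
\sum_{g\ge0,\,d\ge1}N_{g,d}\lambda^{2g-2}Q^d=\sum_{g\ge0,\,d,k\ge1}\frac{n_{g,d}}{k}\Bigl(2\sin\frac{k\lambda}2\Bigr)^{2g-2}Q^{kd}.
\end{equation}
Since \cite{CLLL}, the holomorphic anomaly equations, orbifold regularity and the conifold gap have been proved \cite{CGL1,CGL2,GJR1,CGYZ}. They give a recursion for $n_{g,d}$ in the range $5d>2g-2$, which we call the B-model recursion (see \S\ref{Bmodel}). Together with the Castelnuovo bound of Liu-Ruan \cite{LR}, it confines the initial data to
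\begin{equation}\label{old}
\frac{5d}2\le g-1\le\frac{d^2}{10}+\frac d2 .
\end{equation}
This leaves about $d^2/10$ numbers in degree $d$.

We will lower the right hand side of \eqref{old} by means of the wall-crossing relations
\begin{equation}\label{rel}
\DT(m,d)=\sum_{p\ge1,\ 5p^2<d}\epsilon_p(m,d)\,J(\gamma_p(m,d))+R_{m,d},\quad\text{when } m>\sqrt{d^3/5}.
\end{equation}
(See \S\ref{part1} for the notation.) Here $\DT(m,d)$ counts ideal sheaves of curves of degree $d$ and Euler characteristic $-m$, and $J$ counts two-dimensional sheaves. We treat the numbers $J$ as unknowns and eliminate them.

The outcome is governed by the following continuous increasing function of $d\ge0$, in which $P$ runs over the integers $P\ge0$ in the first line and $P\ge1$ in the second:
\begin{equation}\label{m}
\fm(d)=\begin{cases}
Pd+\frac1{\sqrt5}\bigl(d-\frac{5P(P+1)}2\bigr)^{3/2},&\frac{5P(3P+1)}2\le d\le\frac{5(P+1)(3P+2)}2;\\[5pt]
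\frac{d^2}{10P}+\bigl(P-\frac12\bigr)d-\frac{5(P^3-P)}8,&\frac{5P(3P-1)}2\le d\le\frac{5P(3P+1)}2 .
\end{cases}
\end{equation}
For $d\ge1$ it satisfies
\begin{equation}\label{mbound}
\fm(d)<\sqrt{10d^3/27},\qquad \fm(d)=\sqrt{10d^3/27}+O(d).
\end{equation}
We define the window
$$W=\{(g,d)\mid d\ge1,\ \ 5d/2\le g-1\le\fm(d)\}.$$

\begin{theo}\label{main-1}
Let $g\ge0$ and $d\ge1$, with $(g,d)\notin W$. Then $n_{g,d}$ is given by an effectively computable polynomial in the $n_{g',d'}$ with
$$(g',d')\in W,\qquad g'\le g,\qquad d'<d.$$
In particular this holds whenever $g-1\ge\sqrt{10d^3/27}$.
\end{theo}

For $g\ge2$, let $e(g)$ be the largest integer $d\ge0$ with $\fm(d)<g-1$. By \eqref{mbound}, $e(g)\ge\lfloor(27(g-1)^2/10)^{1/3}\rfloor$. The same quantity for \eqref{old} is about $\sqrt{10g}$.

\begin{theo}\label{main-2}
Let $g\ge2$. All $\Theta_{g,k}$ and all $N_{g,d}$ can be effectively computed from the $\Theta_{g',k'}$ with $2\le g'\le g$ and $k'<2g'-2-5e(g')$.
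\end{theo}

Let $\nu(d)$ be the number of pairs in $W$ of degree $d$. Thus $\nu(d)<0.61\,d^{3/2}$.

\begin{coro}\label{cor}
\begin{enumerate}
\item No initial data are needed for $N_{g,d}$ and $\Theta_{g,k}$ when $2\le g\le60$, nor for $N_{g,d}$ when $d\le23$.
\item Suppose all GW invariants of degree less than $d$ are known. Then any $\nu(d)$ of the numbers $N_{g,d}$ with $2g-2\ge5d$ determine $N_{g,d}$ for every $g$.
\end{enumerate}
\end{coro}

The function $\fm$ is the exact threshold of the relations \eqref{rel}, in every degree. To state this, regard \eqref{rel} as equations for rational numbers $n_{g,d}$ and $J(\gamma)$ (Definition \ref{solution}).

\begin{theo}\label{main-3}
\begin{enumerate}
\item Every choice of rational values $n_{g,d}$ for $g-1\le\fm(d)$ extends to exactly one solution of \eqref{rel}.
\item Every choice of rational values $n_{g,d}$ for $(g,d)\in W$ extends to exactly one solution of \eqref{rel} that satisfies the B-model recursion.
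\end{enumerate}
\end{theo}

We do not remove the initial data altogether, and Theorem \ref{main-3} shows that these relations cannot do so; see \S\ref{after}. Each $N_{g,d}$ can in principle be computed by degeneration, through relative invariants of other varieties \cite{MP}. The concern here, as in \cite{CLLL}, is with recursions among the invariants of the quintic itself.

\medskip

The use of tilt stability to relate curve counts to two-dimensional sheaves is due to Toda \cite{To}. He also noticed that the invariance of $J$ under tensoring by $\cO(1)$ constrains the curve counts. Feyzbakhsh-Thomas \cite{FT} established the wall-crossing formula we use. Feyzbakhsh \cite{Fe} expressed each $J(\gamma)$ through stable pair invariants of sufficiently large degree. Our vanishing in \S\ref{halphen} follows the approach to genus bounds of Macr\`i-Schmidt \cite{MS} and Liu-Ruan \cite{LR}.

The closest earlier work is that of Alexandrov-Feyzbakhsh-Klemm-Pioline-Schimannek \cite{AFKPS}. They proved a stable pair relation of the type \eqref{rel} in a range where only $p=1$ occurs, and used it to supply boundary conditions for the B-model. Further small values of $p$ are treated in \cite{He,AFKPS2}. With the modularity predicted by S-duality as extra input, such computations go past the range of Corollary \ref{cor}, reaching genus $83$ in \cite{He}. The scale $g\sim d^{3/2}$ is familiar in physics from spinning black holes \cite{KKV,AKP}.

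We assume no modularity. The main step of this paper is the simultaneous elimination of the unknowns for all $p$, which ranges up to order $\sqrt d$.

\medskip

In \S2 we describe the walls for rank one classes and prove a vanishing. We derive the relations \eqref{rel} in \S3, and solve them in \S4. In \S5 we combine them with the B-model recursion and the LG/CY correspondence of Guo-Janda-Ruan \cite{GJR2} to finish the proofs.

\section{Walls for rank one classes}

\subsection{Tilt stability}\label{tilt}
Let $H$ be the hyperplane class. By a \emph{class} we mean the vector
$$\alpha=(r,c,s,m)=\bigl(\ch_0,\ \tfrac15H^2\ch_1,\ \tfrac15H\ch_2,\ \ch_3\bigr)$$
of an object of $D^b(X)$. Classes form a lattice, and $r,c\in\ZZ$. A \emph{twist} of a class is its product with some $\cO(k)$. Every rank one class is a twist of a unique
$$v(m,d)=(1,0,-d/5,m),\qquad m,d\in\ZZ .$$
For a rank zero class $\gamma$, we call $p(\gamma)=c$ its \emph{charge}.

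For $w>b^2/2$, tilt stability \cite{BMT,BMS} is defined on the tilted heart $\mathcal A_b$ by the slope $\nu_{b,w}=(s-wr)/(c-br)$. When $c-br>0$, there is a Joyce-Song invariant $J_{b,w}(\alpha)\in\QQ$. It vanishes unless $\mathcal A_b$ contains a $\nu_{b,w}$-semistable object of class $\alpha$.

A \emph{chord} $\ell$ is an open segment joining two points of the parabola $w=b^2/2$. We write $a-\rho<a$ for the $b$-coordinates of its endpoints, and call $\rho$ its width. Its slope is $\sigma=a-\rho/2$. We say that $\alpha$ \emph{lies on} $\ell$ if $c-br>0$ and $\nu_{b,w}(\alpha)=\sigma$ everywhere on $\ell$. In this case, with $x=x_\ell(\alpha)=c-ar$,
\begin{equation}\label{lies}
(r,c,s)=r\,(1,a,a^2/2)+x\,(0,1,\sigma),\qquad x\ge0,\qquad x+r\rho\ge0 .
\end{equation}

We quote three results. For the first two, see \cite{JS}, \cite[\S4 and Appendix C]{FT}, and the summary in \cite[\S2]{Fe}.

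\medskip\noindent
{\bf Wall-crossing.} The function $J_{b,w}(\alpha)$ is locally constant away from a locally finite set of chords on which $\alpha$ lies. If $\alpha$ lies on $\ell$, its values $J^\pm_\ell(\alpha)$ just above and just below $\ell$ satisfy
\begin{equation}\label{JS}
J^+_\ell(\alpha)-J^-_\ell(\alpha)=\sum_{n\ge2}\ \sum_{\alpha_1+\cdots+\alpha_n=\alpha}C(\alpha_1,\dots,\alpha_n)\prod_{i=1}^nJ^+_\ell(\alpha_i),
\end{equation}
where all $\alpha_i$ lie on $\ell$. (In the references, the $\alpha_i$ are classes of semistable objects of slope $\sigma$ at one point of $\ell$. They lie on $\ell$, because the Bogomolov inequality $c^2\ge2rs$ keeps $c-br$ from vanishing on $\ell$.) The coefficients $C$ are explicit rational numbers that depend only on the classes. They vanish if all Euler pairings $\chi(\alpha_i,\alpha_j)$ vanish. If $\alpha=v+\gamma$, with $v$ of rank one and $\gamma$ of rank zero, then
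\begin{equation}\label{two}
C(v,\gamma)+C(\gamma,v)=(-1)^{\chi(v,\gamma)-1}\chi(v,\gamma).
\end{equation}

\medskip\noindent
{\bf Large volume.} For $b<0$ and $w\gg0$, $J_{b,w}(v(m,d))$ is the Donaldson-Thomas invariant $\DT(m,d)$ of subschemes $Z\subset X$ of degree $d$ with $\chi(\cO_Z)=-m$. For $\gamma$ of rank zero and positive charge and $w\gg0$, $J_{b,w}(\gamma)$ is the invariant $J(\gamma)$ of slope semistable sheaves. It is unchanged by twisting.

\medskip\noindent
{\bf Li's inequality} \cite[Theorem 2.8]{Li}. If $b\in\ZZ$ and $w>b^2/2$, the class of any $\nu_{b,w}$-semistable object satisfies
\begin{equation}\label{BMT}
5(c^2-2rs)\,w+(3rm-5cs)\,b+10s^2-3cm\ge0 .
\end{equation}

\subsection{Good chords}
For $d\ge0$ put
$$B(d)=\sqrt{d^3/5},\qquad y(m,d)=m-B(d).$$
For real $x>0$ and real $d$, put $\Lambda_x(d)=0$ if $d\le5x^2$, and
$$\Lambda_x(d)=\frac d{2x}\bigl(\sqrt{d/5}-x\bigr)^2=\frac{d^2}{10x}+\frac{dx}2-B(d)\quad\text{if }d\ge5x^2 .$$
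This function is continuous, non-negative and non-decreasing in $d$.

\begin{lemm}\label{mono}
Let $0<x<x'$. The function $\Lambda_x-\Lambda_{x'}$ vanishes for $d\le5x^2$, and is strictly increasing for $d\ge5x^2$.
\end{lemm}

\begin{proof}
It is the integral of $-\partial_t\Lambda_t(d)$ over $t\in[x,x']$. The integrand is $0$ for $d\le5t^2$. For $d\ge5t^2$ it is $\frac d2\bigl(\frac d{5t^2}-1\bigr)$, which is strictly increasing in $d$.
\end{proof}

\begin{defi}
Let $\alpha$ lie on $\ell$, and let $x=x_\ell(\alpha)$. We call $\ell$ good for $\alpha$ if $x<\rho$. The defect of $\alpha$ on $\ell$ is
$$\delta_\ell(\alpha)=5\Bigl(\frac{ra^3}6+\frac{x\sigma^2}2+\frac{x^3}{24}\Bigr)-m .$$
\end{defi}

Twisting by $\cO(k)$ adds $k$ to $a$ and $\sigma$, and adds $5(ks+k^2c/2+k^3r/6)$ to $m$. It preserves $\rho$, $x_\ell$ and $J^\pm_\ell$, and by \eqref{lies} it preserves $\delta_\ell$. We need three cases, each obtained by substitution in \eqref{lies}.

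\begin{itemize}
\item[(a)] A class $\gamma$ of rank zero and charge $p>0$ lies on all chords of slope $s/p$, and $x=p$. Its defect does not depend on the chord, and we denote it by $\delta(\gamma)$.
\item[(b)] The class $v(m,0)$ lies on all chords with $a=0$. Here $x=0$ and $\delta_\ell=-m$.
\item[(c)] For $d>0$, the chords of $v(m,d)$ are parametrized by $x$, through
\begin{equation}\label{dx}
a=-x,\qquad d=\tfrac52x(x+\rho),\qquad \sigma=-\frac x2-\frac d{5x}.
\end{equation}
The good chords are those with $0<x<\sqrt{d/5}$, and on them
\begin{equation}\label{defect}
\delta_\ell(v(m,d))=\Lambda_x(d)-y(m,d).
\end{equation}
\end{itemize}
In each case, the chords above a good chord are good.

\begin{lemm}\label{pieces}
Let $\ell$ be good for $\alpha$, and let $\alpha=\alpha_1+\cdots+\alpha_n$, where $n\ge2$ and all $\alpha_i$ lie on $\ell$. Then $\ell$ is good for each $\alpha_i$, each $\alpha_i$ has non-negative rank, and
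\begin{equation}\label{super}
\textstyle\sum_i\delta_\ell(\alpha_i)\le\delta_\ell(\alpha).
\end{equation}
If $\alpha=v(m,d)$, then one summand is a twist of some $v(m',d')$ with $0\le d'<d$. The others have rank zero and positive charge, and $x_\ell(\alpha)\ge1$.
\end{lemm}

\begin{proof}
The numbers $x_i=x_\ell(\alpha_i)$ are non-negative, and their sum is $x_\ell(\alpha)<\rho$. Thus $x_i<\rho$, and $x_i+r_i\rho\ge0$ forces $r_i\ge0$. The defect is a linear function of the class plus $5x^3/24$, which gives \eqref{super}.

If $\alpha=v(m,d)$, exactly one summand has rank one. Each of the others has $x_i=p(\alpha_i)\ge1$. So the rank one summand has $x_i<x_\ell(\alpha)$. The formula $d=\frac52x(x+\rho)$, which holds for every rank one class on $\ell$, gives $0\le d'<d$.
\end{proof}

\subsection{A vanishing}\label{halphen}

\begin{prop}\label{van}
Let $\alpha$ have rank zero or one, and let $\ell$ be good for $\alpha$.
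\begin{enumerate}
\item If $\alpha$ has rank zero, then $J^\pm_\ell(\alpha)=J(\alpha)$. If $\alpha=v(m,d)$ with $d\le1$, then $J^\pm_\ell(\alpha)=\DT(m,d)$.
\item If $\delta_\ell(\alpha)<0$, then $J^\pm_\ell(\alpha)=0$.
\end{enumerate}
\end{prop}

\begin{proof}
Consider \eqref{JS} on a good chord. If $\alpha$ has rank zero, then by Lemma \ref{pieces} all summands have rank zero. They have the same slope, so their Euler pairings vanish. If $\alpha=v(m,d)$ with $d\le1$, then $x<1$ and there is no decomposition. In both cases the invariant is constant up to large volume. This proves (1).

For (2), assume that $J^+_\ell(\alpha)$ or $J^-_\ell(\alpha)$ is non-zero. We show that $\delta_\ell(\alpha)\ge0$.

Let $\alpha$ have rank zero and charge $p$. By (1), there are semistable objects on chords of width $\rho>p$ arbitrarily close to $p$. As $\rho>1$, such a chord contains a point with $b\in\ZZ$. There \eqref{BMT} reads $m\le\frac52p\sigma^2+\frac5{24}p\rho^2$. Letting $\rho\to p$ gives $\delta(\alpha)\ge0$.

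Let $\alpha=v(m,d)$. We argue by induction on $d$. A subscheme of degree $d\le1$ has $\chi(\cO_Z)\ge0$. So in this case $m\le0$ by (1), and $\delta_\ell(\alpha)\ge0$.

Now let $d\ge2$, $x=x_\ell(\alpha)$ and $\xi=\sqrt{d/5}$. Suppose the invariant jumps across a chord $\ell'$ with parameter $x'\in[x,\xi)$. Then some term of \eqref{JS} on $\ell'$ is non-zero. By the rank zero case and the induction hypothesis, its summands have non-negative defect. So $\delta_{\ell'}(\alpha)\ge0$ by \eqref{super}. By \eqref{defect} and Lemma \ref{mono}, $\delta_\ell(\alpha)\ge\delta_{\ell'}(\alpha)\ge0$.

If there is no such jump, there are semistable objects on chords with $x'<\xi$ arbitrarily close to $\xi$. On these chords the range of $b$ contains $[-2\xi,-\xi]$, which contains an integer because $\xi>1/2$. There $w=\sigma b-d/5$, and \eqref{BMT} reads $b\,(2d\sigma+3m)\ge0$. Thus
$$m\le\frac{2d}3\Bigl(\frac{x'}2+\frac d{5x'}\Bigr).$$
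Letting $x'\to\xi$ gives $y(m,d)\le0$, and \eqref{defect} gives $\delta_\ell(\alpha)\ge0$.
\end{proof}

\section{Wall-crossing relations, part 1}\label{part1}

\subsection{Deriving the relations}
By Proposition \ref{van}, $J(\gamma)=0$ when $\delta(\gamma)<0$, and we omit such terms from all formulas. An \emph{unknown} is a rank zero class $\gamma$, taken up to twist, with $p(\gamma)\ge1$ and $\delta(\gamma)\ge0$.

For $p\ge1$ let
$$\gamma_p(m,d)=v(m,d)-[\cO(-p)].$$
Every rank zero class of charge $p$ has this form, and twisting it by $\cO(-1)$ increases $d$ by $5p$. Hence:
\begin{equation}\label{rep}
\parbox{0.82\textwidth}{each unknown of charge $p$ has exactly one representative $\gamma_p(m,d)$ with $d$ in a given half-open interval of length $5p$.}
\end{equation}
If $5p^2<d$, both $\cO(-p)$ and $\gamma_p(m,d)$ lie on the chord of $v(m,d)$ with $x=p$, and
\begin{equation}\label{deltap}
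\delta(\gamma_p(m,d))=\Lambda_p(d)-y(m,d).
\end{equation}
We set $\epsilon_p(m,d)=(-1)^{\chi-1}\chi$, where
$$\chi=\chi\bigl(\cO(-p),\gamma_p(m,d)\bigr)=m-pd+\tfrac56p(p^2+5).$$
If $5p^2<d$ and $m>B(d)$, then $m>pd$. Therefore
\begin{equation}\label{nonzero}
\epsilon_p(m,d)\ne0\quad\text{when }5p^2<d\text{ and }m>B(d).
\end{equation}

We call a polynomial \emph{universal} if it can be effectively computed from the coefficients in \eqref{JS}, without knowing any invariant of positive degree or charge.

\begin{defi}\label{lower}
A universal polynomial is of lower order for $(m,d)$ if
\begin{enumerate}
\item its variables are among the $\DT(m',d')$ with $0\le d'<d$, and the $J(\gamma)$ with
$$0\le\delta(\gamma)<\Lambda_{p(\gamma)}(d)-y(m,d);$$
\item each of its monomials contains some $J(\gamma)$.
\end{enumerate}
\end{defi}

\begin{prop}\label{expand}
Let $d\ge1$, and let $\ell$ be a good chord for $v(m,d)$, with parameter $x$. Then
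$$\DT(m,d)=J^+_\ell(v(m,d))+\sum_{1\le p<x}\epsilon_p(m,d)\,J(\gamma_p(m,d))+R,$$
where $R$ is of lower order for $(m,d)$ and involves only charges less than $x$.
\end{prop}

\begin{proof}
We use induction on $d$, and write $y=y(m,d)$. The difference $\DT(m,d)-J^+_\ell(v(m,d))$ is the sum of \eqref{JS} over the chords $\ell'$ with parameter $z<x$.

By Lemma \ref{pieces}, a term on $\ell'$ has one summand $v'$ that is a twist of some $v(m',d')$ with $d'<d$. It also has $k\ge1$ rank zero summands $\beta_i$, of charges $p_i$. Writing $x'=x_{\ell'}(v')$, we have $x'+\sum p_i=z$. By Proposition \ref{van} we may discard the term unless all defects are non-negative. By \eqref{super} and \eqref{defect},
\begin{equation}\label{budget}
\delta_{\ell'}(v')+\textstyle\sum_i\delta(\beta_i)\le\Lambda_z(d)-y .
\end{equation}
The terms that remain form a finite computable list. Indeed, the integers $d'<d$ and $\sum p_i<x$ determine the slope of $\ell'$, and hence $\ell'$. Then \eqref{budget} bounds the last coordinate of each summand.

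Consider the factors $J^+_{\ell'}(\beta_i)=J(\beta_i)$. As $p_i\le z<\sqrt{d/5}$, Lemma \ref{mono} and \eqref{budget} give $\delta(\beta_i)\le\Lambda_{p_i}(d)-y$. Equality forces $p_i=z$ and $\delta_{\ell'}(v')=0$. In that case $k=1$ and $x'=0$, so $d'=m'=0$ and $v'=[\cO(-z)]$. By \eqref{two} and $\DT(0,0)=1$, these terms give the sum over $p$ in the statement. In every other term, all $J(\beta_i)$ satisfy the strict inequality of Definition \ref{lower}.

Consider the factor $J^+_{\ell'}(v')$. If $d'=0$, it is $\DT(m',0)$. If $d'>0$, the induction hypothesis and \eqref{deltap} express it as a universal polynomial in invariants $\DT$ of degree at most $d'$, and in $J(\gamma)$ with
$$p=p(\gamma)<x',\qquad \delta(\gamma)\le\Lambda_p(d')-y(m',d').$$
For such $\gamma$, \eqref{defect}, \eqref{budget} and Lemma \ref{mono} give
\begin{align*}
\delta(\gamma)&\le\Lambda_p(d')-\Lambda_{x'}(d')+\delta_{\ell'}(v')\\
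&\le\Lambda_p(d)-\Lambda_{x'}(d)+\Lambda_z(d)-y\ <\ \Lambda_p(d)-y .
\end{align*}
The last step uses $x'<z<\sqrt{d/5}$. So the other terms are of lower order for $(m,d)$.
\end{proof}

\begin{coro}\label{relations}
For $d\ge1$ and $m>B(d)$, the relation \eqref{rel} holds, with $R_{m,d}$ of lower order for $(m,d)$.
\end{coro}

\begin{proof}
Choose $x<\sqrt{d/5}$ larger than every integer below $\sqrt{d/5}$, and such that $\Lambda_x(d)<y(m,d)$. Then $J^+_\ell(v(m,d))=0$ by Proposition \ref{van}. Apply Proposition \ref{expand}.
\end{proof}

We refer to it as the relation $(m,d)$. Its right hand side is identically zero when $y(m,d)>\Lambda_1(d)$.

\begin{exam}
{\rm For $(m,d)=(15,10)$, $(30,15)$ and $(50,20)$ we have $y(m,d)=\Lambda_1(d)$, so $R_{m,d}=0$. The only unknown is $\gamma=[\cO_H]$, and the three relations give $-10J(\gamma)$, $-20J(\gamma)$ and $35J(\gamma)$. With $J(\gamma)=5$ these are the values $-50$, $-100$ and $175$ on the Castelnuovo bound found in \cite{LR}.}
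\end{exam}

\subsection{Passing to Gopakumar-Vafa invariants}
For each $d$, only finitely many $n_{g,d}$ are non-zero \cite{DIW}. Let $M(u)=\prod_{n\ge1}(1-u^n)^{-n}$. The GW/DT correspondence for the quintic \cite{PP,Br,BF} states that
\begin{equation}\label{GWDT}
\begin{split}
\sum_{m,d}&\DT(m,d)\,u^{-m}Q^d\\
&=M(-u)^{-200}\exp\sum_{g,d,k}\frac{n_{g,d}}k\bigl(2-(-u)^k-(-u)^{-k}\bigr)^{g-1}Q^{kd},
\end{split}
\end{equation}
where each coefficient of $Q$ is expanded as a Laurent series in $u$.

The coefficient of $Q^d$ is $M(-u)^{-200}\sum_gn_{g,d}\,u^{1-g}(1+u)^{2g-2}$, plus terms that involve only lower degrees. Suppose the lower degrees are given. Then, for each integer $m_0\ge-1$, the two collections
\begin{equation}\label{triang}
\{\DT(m,d)\}_{m\ge m_0}\quad\text{and}\quad\{n_{g,d}\}_{g-1\ge m_0}
\end{equation}
determine each other by a unitriangular affine transformation.

\begin{defi}\label{solution}
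A solution of \eqref{rel} consists of rational numbers $n_{g,d}$, finitely many of them non-zero for each $d$, and a rational number $J(\gamma)$ for each unknown. We require that all the relations \eqref{rel} hold when $\DT(m,d)$ is defined by \eqref{GWDT}.
\end{defi}

By Corollary \ref{relations}, the invariants of $X$ form a solution.

\section{Wall-crossing relations, part 2}

A single relation contains unknowns of many charges, so we must choose which unknown to solve it for. We fix a degree $D\ge1$, and cut the degrees below $D$ into consecutive blocks of lengths $5,10,15,\dots$. The relations in the $p$-th block will be solved for the unknowns of charge $p$. We first construct weights that make this procedure triangular.

\subsection{Weights and levels}
For $p\ge0$ let $D_p=D-\frac52p(p+1)$, so that $D_0=D$ and $D_{p-1}-D_p=5p$. For $p\ge1$ let
$$A_p=\sum_{j\ge p}\bigl(\Lambda_j(D_j)-\Lambda_{j+1}(D_j)\bigr),\qquad h_p=\Lambda_p-A_p,\qquad h=\max_{p\ge1}h_p .$$
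The terms of the sum are non-negative, and the $j$-th term vanishes unless $D_j>5j^2$. In particular,
\begin{equation}\label{Ap}
A_p\ge0,\qquad\text{and}\qquad A_p>0\ \text{ implies }\ D_p>5p^2 .
\end{equation}
For fixed $d$ we have $h_p(d)=0$ for large $p$. So $h$ is well defined, and $h\ge0$.

\begin{lemm}\label{blocks}
Let $d\le D$. If $D_p\le d\le D_{p-1}$, then $h_p(d)=h(d)$. The converse holds when $d>5p^2$.
\end{lemm}

\begin{proof}
By the choice of the $A_j$, the function $h_j-h_{j+1}$ vanishes at $D_j$. By Lemma \ref{mono} it is non-decreasing, and strictly increasing on $[5j^2,\infty)$. So for $D_p\le d\le D_{p-1}$, the sequence $h_j(d)$ is non-decreasing for $j\le p$ and non-increasing for $j\ge p$.

Now let $d>5p^2$. If $d<D_p$, then $h_p(d)<h_{p+1}(d)$. If $d>D_{p-1}$, then $p\ge2$ and $h_p(d)<h_{p-1}(d)$.
\end{proof}

We define the \emph{weight} of an unknown to be
$$\wt(\gamma)=\delta(\gamma)-A_{p(\gamma)}.$$
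We define the \emph{level} of a relation $(m,d)$ with $d\le D$ to be $h(d)-y(m,d)$. Both notions depend on $D$.

\begin{lemm}\label{level}
Let $d\le D$. Every unknown in the relation $(m,d)$ has weight at most its level. Equality holds exactly for those $\gamma_p(m,d)$ with $D_p\le d\le D_{p-1}$, and these do not occur in $R_{m,d}$.
\end{lemm}

\begin{proof}
By \eqref{deltap}, $\wt(\gamma_p(m,d))=h_p(d)-y(m,d)$ when $5p^2<d$. By Definition \ref{lower}, an unknown of charge $p$ in $R_{m,d}$ has weight less than $h_p(d)-y(m,d)$. Now apply Lemma \ref{blocks}.
\end{proof}

\subsection{The threshold}

\begin{lemm}\label{threshold}
We have $\fm(D)=B(D)+h(D)$. Thus the relation $(m,D)$ has negative level if and only if $m>\fm(D)$.
\end{lemm}

\begin{proof}
By Lemma \ref{blocks}, $h(D)=\Lambda_1(D)-A_1$. Regrouping the terms,
\begin{equation}\label{sum}
B(D)+h(D)=B(D)+\sum_{p\ge1}\bigl(\Lambda_p(D_{p-1})-\Lambda_p(D_p)\bigr).
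\end{equation}
The $p$-th term of the sum is $D-B(D_{p-1})+B(D_p)$ if $D_p\ge5p^2$. It is zero if $D_{p-1}\le5p^2$.

The first range in \eqref{m} is $5P^2\le D_P\le5(P+1)^2$. There \eqref{sum} telescopes to $PD+B(D_P)$. The second range is $D_P\le5P^2\le D_{P-1}$. There it telescopes to
$$(P-1)D+\frac{D_{P-1}^2}{10P}+\frac{PD_{P-1}}2=\frac{D^2}{10P}+\Bigl(P-\frac12\Bigr)D-\frac{5(P^3-P)}8 .\qedhere$$
\end{proof}

The computation is valid for all real $D\ge0$, so $\fm$ is continuous. It is increasing because each branch of \eqref{m} is.

\begin{lemm}\label{size}
The estimates \eqref{mbound} hold. Moreover $\fm(D)<5D/2$ for $1\le D\le23$, and $\fm(D)>5D/2$ for $D\ge24$.
\end{lemm}

\begin{proof}
Write $D=\frac{15}2t^2$ with $t>0$, so that $\sqrt{10D^3/27}=\frac{25}2t^3$.

In the first range of \eqref{m} we have $P<t$ and $\fm(D)\le\phi(P)$, where $\phi(x)=xD+B(D-\frac52x^2)$. For $0\le x<t$,
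$$\phi'(x)=\tfrac{15}2\Bigl(t^2-x\sqrt{(3t^2-x^2)/2}\Bigr)>0,$$
because $2t^4-x^2(3t^2-x^2)=(t^2-x^2)(2t^2-x^2)$. Hence $\fm(D)<\phi(t)=\frac{25}2t^3$.

In the second range $|t^2-P^2|\le P/3$, so $|t-P|\le1/3$. Expanding gives
$$\fm(D)-\frac{25}2t^3=\frac5{8P}(t-P)^2(9t^2-2Pt-P^2)-\frac D2+\frac{5P}8 .$$
The right hand side is $O(D)$, and it is at most $\frac D{12}-\frac D2+\frac D8<0$. Ranges of the second kind occur at gaps $O(\sqrt D)$, and $\fm$ is increasing. So the error is $O(D)$ for all $D$. This proves \eqref{mbound}.

For $1\le D\le10$, \eqref{m} gives $\fm(D)\le3D/2$. For $D\ge10$, dropping the terms $p\ge2$ of \eqref{sum} gives $\fm(D)\ge D+B(D-5)$, with equality for $D\le25$. The difference $B(D-5)-3D/2$ has the sign of $4(D-5)^3/D^2-45$. This function is increasing, negative at $23$, and positive at $24$.
\end{proof}

\subsection{Eliminating the unknowns}

\begin{prop}\label{elim}
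In any solution of \eqref{rel}, each $J(\gamma)$ with $\wt(\gamma)<0$, and each $\DT(m,D)$ with $m>\fm(D)$, is given by a universal polynomial in the $\DT(m',d')$ with $d'<D$.
\end{prop}

\begin{proof}
By \eqref{Ap} and \eqref{rep}, there are finitely many unknowns of negative weight. Order them by increasing weight, and for equal weights by decreasing charge.

Let $\gamma$ be one of them, of charge $p$. Then $A_p>\delta(\gamma)\ge0$, so $D_p>5p^2$ by \eqref{Ap}. Use \eqref{rep} to write $\gamma=\gamma_p(m,d)$ with
$$D_p\le d<D_{p-1}.$$
Then $5p^2<d<D$. By \eqref{deltap} and Lemma \ref{blocks},
$$y(m,d)=h(d)-\wt(\gamma)>0 .$$
So the relation $(m,d)$ is available, and its level is $\wt(\gamma)$. It contains $J(\gamma)$ with the coefficient $\epsilon_p(m,d)$, which is non-zero by \eqref{nonzero}. By Lemma \ref{level}, $J(\gamma)$ does not occur in $R_{m,d}$, and every other unknown in the relation has smaller weight, or has equal weight and charge $p+1$. Thus the relation expresses $J(\gamma)$ through earlier unknowns and invariants $\DT$ of degree at most $d$. The first claim follows by induction.

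If $m>\fm(D)$, then $m>B(D)$, and the relation $(m,D)$ has negative level. By Lemma \ref{level} it contains only unknowns of negative weight. This gives the second claim.
\end{proof}

\begin{coro}\label{high}
Let $g-1>\fm(d)$. In any solution of \eqref{rel}, $n_{g,d}$ is given by one and the same effectively computable polynomial in the $n_{g',d'}$ with $d'<d$ and $g'-1\le\fm(d')$. All of these have $g'<g$.
\end{coro}

\begin{proof}
Combine Proposition \ref{elim} with \eqref{triang}, and use induction on $d$. The last statement holds because $\fm$ is increasing.
\end{proof}

\subsection{The remaining invariants are free}

\begin{proof}[Proof of Theorem \ref{main-3}\,(1)]
For fixed $p$ and large $D$,
$$A_p\ge\Lambda_p(D_p)-\Lambda_{p+1}(D_p)=\frac{D_p^2}{10p(p+1)}-\frac{D_p}2 .$$
So each unknown has negative weight for all large $D$. Uniqueness now follows from Corollary \ref{high} and Proposition \ref{elim}.

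We construct the solution by induction on $D$, starting with all $J(\gamma)=0$. Suppose we have $n_{g,d}$ for $d<D$, and values $J(\gamma)$, such that all relations of degree less than $D$ hold.

For $m>\fm(D)$, define $\DT(m,D)$ by the relation $(m,D)$. These numbers vanish for large $m$. By \eqref{triang} they determine $n_{g,D}$ for $g-1>\fm(D)$. Give the other $n_{g,D}$ their prescribed values. Now all $\DT(m,d)$ with $d\le D$ are fixed, and all relations of negative level hold.

There are finitely many relations $(m,d)$ with $d\le D$ and non-negative level. Given one, choose $p$ with
$$D_p<d\le D_{p-1}.$$
Then $\Lambda_p(d)=h(d)+A_p\ge y(m,d)>0$. Hence $5p^2<d$ and $\delta(\gamma_p(m,d))\ge0$. So $\gamma_p(m,d)$ is an unknown, which we call the pivot of the relation. Its weight equals the level, and its coefficient is non-zero by \eqref{nonzero}. By \eqref{rep}, distinct relations have distinct pivots. By Lemma \ref{level}, every other unknown in the relation has smaller weight, or has equal weight and charge $p-1$.

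Take these relations in order of increasing level, and for equal levels in order of increasing $p$. Make each of them hold by changing the value of its pivot. This disturbs no relation treated earlier. It also disturbs no relation of negative level, since pivots have non-negative weight. At the end, all relations of degree at most $D$ hold.

Each $J(\gamma)$ is changed for only finitely many $D$, because its weight is eventually negative. Each relation contains finitely many unknowns. So the final values form a solution.
\end{proof}

\section{Algorithms for GW and FJRW invariants}

\subsection{The B-model recursion}\label{Bmodel}
The GW invariants of genus zero and one are known \cite{Gi,Zi}, and so are the constants $N_{g,0}$. For $g\ge2$, let
$$F_g^{\rm CY}=\sum_{d\ge0}N_{g,d}Q^d,\qquad F_g^{\rm LG}=\sum_{k\ge0}c_{g,k}\Theta_{g,k}\frac{\tau^k}{k!},$$
where the $c_{g,k}$ are explicit non-zero normalizing constants.

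Let $q$ be the B-model coordinate, let $L^{-5}=1-5^5q$, and let $I_0$ be the leading period. In the CY phase, $I_0$, $L$ and $Q/q$ are power series in $q$ with constant term $1$. In the LG phase $q=t^{-5}$, and $I_0$, $L$ and $\tau$ are power series in $t$ with a simple zero at $t=0$. We quote the following results.

\begin{theo}\label{structure}
Let $g\ge2$ and $r=\lfloor(2g-2)/5\rfloor$.
\begin{enumerate}
\item \cite[Theorem 1.1]{GJR2} In both phases $F_g=(I_0/L)^{2g-2}P_g$, for the same polynomial $P_g$ in $L$ and four explicit generators built from the periods.
\item \cite{CGL1,CGL2,GJR1,CGYZ} The lower genus potentials determine $P_g$ effectively, up to adding
\begin{equation}\label{amb}
\sum_{j=0}^rb_j\,(1-L^{-5})^jL^{2g-2},\qquad b_j\in\QQ .
\end{equation}
\end{enumerate}
\end{theo}

Statement (2) is the count of \cite{HKQ}; see also \cite[Appendix A]{LR}. The Feynman rule leaves an ambiguity $L^{3-3g}\sum_{i=0}^{3g-3}f_iL^{5i}$. The conifold gap fixes $f_i$ for $i\ge g$, and orbifold regularity fixes $f_i$ for $5i<3g-3$. Each step is polynomial in the lower genus data.

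The $j$-th term of \eqref{amb} contributes $b_j(5^5q)^jI_0^{2g-2}$ to $F_g$. Apart from the factor $b_j$, this series has
\begin{equation}\label{orders}
\text{order exactly $j$ in $Q$,}\qquad\text{order exactly $2g-2-5j$ in $\tau$.}
\end{equation}
So $N_{g,0},\dots,N_{g,j}$ determine $b_0,\dots,b_j$ for each $j\le r$. By induction on $g$ and \eqref{GV}, we get effectively computable polynomials $\Phi_{g,d}$ with
\begin{equation}\label{Brec}
n_{g,d}=\Phi_{g,d}\bigl(n_{g',d'}:\ g'\le g,\ 5d'\le2g'-2\bigr),\quad\text{when }5d>2g-2 .
\end{equation}
This is the B-model recursion. Every argument of $\Phi_{g,d}$ has $d'<d$.

\subsection{GW invariants}

\begin{proof}[Proof of Theorem \ref{main-1}]
If $(g,d)\notin W$, then $5d>2g-2$ or $g-1>\fm(d)$. Apply \eqref{Brec} in the first case, and Corollary \ref{high} in the second. Either one expresses $n_{g,d}$ through invariants with $g'\le g$ and $d'<d$. The theorem follows by induction on $d$, and its last sentence follows from \eqref{mbound}.
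\end{proof}

\begin{proof}[Proof of Theorem \ref{main-3}\,(2)]
The previous proof applies to any solution of \eqref{rel} and \eqref{Brec}. This gives uniqueness.

For existence, take the invariants of $X$ in degrees $d\le23$. By Lemma \ref{size}, $W$ contains no pair of such a degree. For $d\ge24$, the same lemma shows that the three ranges
$$5d>2g-2,\qquad (g,d)\in W,\qquad g-1>\fm(d)$$
are disjoint. Define $n_{g,d}$ on them, inductively in $d$, by \eqref{Brec}, by the prescribed values, and by the polynomials of Corollary \ref{high}, respectively.

This array satisfies \eqref{Brec} and the formulas of Corollary \ref{high} in all degrees. By part (1), some solution of \eqref{rel} agrees with it for $g-1\le\fm(d)$. By Corollary \ref{high}, the two agree everywhere.
\end{proof}

\subsection{FJRW invariants}

\begin{proof}[Proof of Theorem \ref{main-2}]
By induction on $g$, we may assume that all lower genus potentials are known. For $1\le d\le e(g)$ we have $g-1>\fm(d)$. So Corollary \ref{high} evaluates $n_{g,d}$ from lower genus, and \eqref{GV} gives $N_{g,d}$. By \eqref{orders}, this determines $b_j$ for $j\le\min(e(g),r)$.

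By \eqref{orders} again, $\Theta_{g,2g-2-5j}$ is a non-zero multiple of $b_j$, plus known terms and terms in $b_{j+1},\dots,b_r$. For $e(g)<j\le r$ these invariants are among the given data. They determine the remaining $b_j$, by descending induction on $j$. Thus $P_g$ is known, and so are both potentials.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By Lemma \ref{size}, each $(g,d)\in W$ has $d\ge24$, and hence $g\ge61$. Apart from those that vanish by the congruence condition, the data in Theorem \ref{main-2} are the $\Theta_{g',2g'-2-5d'}$ with $(g',d')\in W$. So (1) follows from Theorems \ref{main-1} and \ref{main-2}.

For (2), Theorem \ref{main-1} gives $n_{g,d}$ for $(g,d)\notin W$, so we may assume $\nu(d)>0$. Let $g_0\le g\le g_1$ be the range with $(g,d)\in W$. It remains to find
$$f(\lambda)=\sum_{g=g_0}^{g_1}n_{g,d}\Bigl(2\sin\frac\lambda2\Bigr)^{2g-2}=\sum_{j=0}^{g_1-1}z_j\cos j\lambda .$$
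For $g\ge2$, the coefficient of $\lambda^{2g-2}$ in $f$ is a non-zero multiple of $\sum_{j\ge1}z_jj^{2g-2}$. It vanishes for $2\le g<g_0$. By \eqref{GV}, it is known for each of the $\nu(d)=g_1-g_0+1$ chosen genera, all of which are at least $g_0$.

This gives $g_1-1$ linear equations for $z_1,\dots,z_{g_1-1}$. Their matrix is a generalized Vandermonde matrix with distinct positive nodes and distinct exponents, so it is invertible. Finally, $f(0)=0$ gives $z_0$.
\end{proof}

\subsection{What remains}\label{after}
The first entries of $W$ are $n_{61,24}$ and $n_{62,24}$. In degree at most $D$, the window has $\frac25\sqrt{10/27}\,D^{5/2}+O(D^2)$ entries, while \eqref{old} has $D^3/30+O(D^2)$. Theorem \ref{main-3} concerns only the relations \eqref{rel} and \eqref{Brec}, and it leaves two questions open.
\begin{enumerate}
\item We have not used the duality symmetry of the numbers $J(\gamma)$, their predicted modularity, or the walls whose summands have other ranks. How far do these lower the constant $\sqrt{10/27}$?
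\item Even if all $J(\gamma)$ were known, \eqref{rel} would not determine the $n_{g,d}$ with $g-1\le\sqrt{d^3/5}$. Is there a recursion among the invariants of the quintic that reaches this part of $W$?
\end{enumerate}

\end{document}
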